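\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cont}{\mathrm{Cont}_0}
\newcommand{\G}{\widetilde{\mathrm{Cont}_0}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\mas}{mas}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The discriminant metric for hyperbolic three-manifolds]{Unboundedness of the discriminant metric for hyperbolic contact three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a closed contact $3$-manifold supported by an open book with connected binding and pseudo-Anosov monodromy of fractional Dehn twist coefficient greater than one. We prove that the discriminant, oscillation and fragmentation norms are unbounded, both on the identity component of its contactomorphism group and on the universal cover, and that these groups carry a non-trivial homogeneous quasimorphism. Such manifolds are hyperbolic, and they are generic among the tight contact manifolds given by random open books. The proof transports Givental's non-linear Maslov index from a lens space, through the covering associated to a closed orbit of a pseudo-Anosov flow. The same method gives infinitely many independent quasimorphisms for the unit cotangent bundle of any aspherical non-orientable closed surface. In contrast, the oscillation metric of the standard $3$-torus is bounded.
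\end{abstract}

\maketitle

\section{Introduction}\label{section: introduction}

Hofer's metric turns the Hamiltonian group of any symplectic manifold into a geometric object. Eliashberg and Polterovich \cite{EP} asked what geometry, if any, is carried by contactomorphism groups, and introduced the bi-invariant relation $\leq$ defined by non-negative contact isotopies. Colin and Sandon \cite{CS} later constructed a bi-invariant metric on the universal cover $\G(M,\xi)$ of the identity component $\Cont(M,\xi)$, for every closed cooriented contact manifold.

Their construction goes as follows. A \emph{discriminant point} of a contactomorphism is a fixed point at which the contact form is preserved. A contact isotopy $\{\phi_t\}$ is \emph{embedded} if $\phi_s^{-1}\phi_t$ has no discriminant points for $s\neq t$. The \textbf{discriminant norm} is the word norm with respect to embedded isotopies, and the \emph{zigzag norm} is the word norm with respect to those that are moreover positive or negative. The \textbf{oscillation norm} of an element is the least number of positive factors in a word of the second kind representing it, plus the least number of negative factors. The \emph{fragmentation norm} is the word norm with respect to isotopies supported in Darboux balls.

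These norms take integer values, so they carry large scale information only when they are unbounded. The main problem left open in \cite{CS} is to decide when this happens. It does for $\R P^{2n+1}$ \cite{CS}, for lens spaces \cite{GKPS}, and more generally for strongly orderable manifolds with a periodic Reeb flow \cite{Ar} (see also \cite{FPR,AA}). The quasimorphisms on $\G$ constructed in \cite{Giv,BZ,GKPS,Za} also live on manifolds with a periodic Reeb flow. In dimension $3$ all these manifolds are Seifert fibered. On the other hand, every conjugation-invariant norm is bounded for spheres \cite{FPR} and for open books with flexible pages \cite{CM}. Colin and Sandon suggested that periodicity should be unnecessary, and that unboundedness should instead be caused by a non-contractible closed orbit.

We will show that in dimension $3$ a single orbit is indeed enough, provided that the flow twists around it by a fraction of a turn. The norms will be estimated by means of the following objects.

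\begin{defi}
A \emph{Maslov quasimorphism} is a homogeneous quasimorphism $\mu:\G(M,\xi)\to\R$ that is monotone for $\leq$, positive on every positive isotopy, and bounded on the set of embedded isotopies.
\end{defi}

\begin{thm}\label{theorem: main}
Let $(M,\xi)$ be a closed contact $3$-manifold supported by an open book with connected binding and pseudo-Anosov monodromy, whose fractional Dehn twist coefficient is greater than $1$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item There is a Maslov quasimorphism on $\G(M,\xi)$ that descends to $\Cont(M,\xi)$.
\item On both groups the discriminant, zigzag, oscillation and fragmentation norms grow linearly along every Reeb flow. Neither group is uniformly perfect.
\end{enumerate}
\end{thm}

These manifolds are hyperbolic \cite[Theorem 8.3]{IK}, so they have no circle action. As far as we know, no unbounded conjugation-invariant norm was known for any contact structure on a closed hyperbolic $3$-manifold. The phenomenon is not a smooth one, because all conjugation-invariant norms on $\mathrm{Diff}_0(M)$ are bounded \cite{BIP}. The question whether the same always holds for $\Cont(M,\xi)$ is recorded in \cite{Ar}; in dimension $3$ the answer is thus negative.

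The hypothesis of Theorem \ref{theorem: main} is generic in the following sense.

\begin{cor}\label{corollary: random}
Run a symmetric random walk, with finite generating support, on the mapping class group of a surface of genus at least $2$ with one boundary component. Conditioned on being tight, the contact manifold supported by the open book obtained after $n$ steps satisfies the conclusions of Theorem \ref{theorem: main} with probability tending to $1$ as $n\to\infty$.
\end{cor}

Theorem \ref{theorem: main} is a special case of a statement about flows. Consider an open book with pseudo-Anosov monodromy and any number of binding components $B_i$. The fractional Dehn twist coefficient at $B_i$ has the form $c_i=k_i/n_i$, where $n_i$ is the number of stable prongs of the monodromy there \cite{HKM1}. If $k_i\geq2$ for all $i$, then Fried's construction \cite{Fr} turns the suspension of the monodromy into a pseudo-Anosov flow on $M$, in which $B_i$ is a closed orbit with $k_i$ prongs. We call a closed orbit \emph{twisted} if its first return map permutes its stable prongs non-trivially. Thus a regular orbit is twisted if it is negative hyperbolic, and $B_i$ is twisted if $1/c_i\notin\Z$.

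\begin{thm}\label{theorem: twisted}
Let $(M,\xi)$ be a closed hyperbolic contact $3$-manifold, supported by an open book with pseudo-Anosov monodromy and $k_i\geq2$ for all $i$. If the associated flow has a twisted closed orbit, then the conclusions of Theorem \ref{theorem: main} hold.
\end{thm}

For a hyperbolic manifold and a connected binding, this covers all positive coefficients other than $1,\frac12,\frac13,\dots$

The orbit enters the proof through the associated covering of $M$, which is an open solid torus. The \emph{width} of a tight open solid torus is the supremum of the slopes of the convex tori surrounding its core. A change of framing changes it by an integer.

\begin{thm}\label{theorem: width}
Let $(M,\xi)$ be a closed universally tight contact $3$-manifold. If it is covered by an open solid torus whose width is finite and not an integer, then $\G(M,\xi)$ has a Maslov quasimorphism.
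\end{thm}

The idea is that compact parts of such a covering embed in a lens space, in such a way that what they miss is displaceable. A contact isotopy of $M$ can therefore be lifted, cut off and measured by the non-linear Maslov index of Givental \cite{Giv} and Granja, Karshon, Pabiniak and Sandon \cite{GKPS}, and the cut-off only causes a bounded error. For a closed orbit of the flow above, we show that the width equals the slope of the stable leaf.

Slopes have been used as invariants of solid tori by Eliashberg \cite{El1}, Etnyre and Honda \cite{EH} and Tripp \cite{Tr}. Bowden and Colin \cite{BC} have recently used slopes in the coverings associated to elements of $\pi_1(M)$ to study Anosov flows. Reeb flows modelled on pseudo-Anosov flows appear in the work of Colin and Honda \cite{CH} and Zung \cite{Zu}. Pulling back quasimorphisms by embeddings is a familiar device for compactly supported Hamiltonian diffeomorphisms \cite{EnP}.

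Our last result shows that, at least for the oscillation norm, non-contractible orbits alone do not suffice.

\begin{thm}\label{theorem: surfaces}
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item If $Q\neq\R P^2$ is a closed non-orientable surface, then $\G(S^*Q)$ has infinitely many linearly independent Maslov quasimorphisms.
\item The oscillation norm on $\G(S^*T^2)$ is at most $4$.
\end{enumerate}
\end{thm}

The manifold $S^*T^2=T^3$ is orderable \cite{EP}, has non-contractible closed Reeb orbits, and doubly covers the unit cotangent bundle of the Klein bottle.

The paper is structured as follows. In Section \ref{section: covering} we associate a quasimorphism to a suitable covering, and in Section \ref{section: discriminant} we relate it to the discriminant metric. Theorem \ref{theorem: width} is proved in Section \ref{section: width}. In Section \ref{section: open books} we compute widths for open books, and in Section \ref{section: descent} we pass to $\Cont$ and complete the proofs of the main results. Section \ref{section: surfaces} treats unit cotangent bundles.

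\section{The non-linear Maslov index of a covering}\label{section: covering}

All manifolds are connected, contact embeddings preserve coorientations, and contact isotopies start at the identity. We will use that a homogeneous quasimorphism is additive on commuting elements, and that an inequality between contact Hamiltonians implies the same inequality between the classes they generate \cite{EP}.

For an integer $p\geq2$ let $L=S^3/\Z_p$, where $\Z_p$ acts on $\C^2$ by scalars. This is the prequantization of a sphere of area $p$. Its standard contact form $\alpha_0$ has a Reeb flow $r_t$ of period $1$. There is a moment map $\rho:L\to[0,p]$, and on the solid torus $\{\rho<p\}$ we have
$$\alpha_0=dz+\rho\,d\theta,\qquad \theta,z\in\R/\Z.$$
We write $U_a=\{\rho\leq a\}$, and call $T=\{\rho=p/2\}$ the Clifford torus. The unitary map exchanging the coordinates of $\C^2$ turns $\rho$ into $p-\rho$, so it displaces each component of $L\setminus T$.

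\begin{thm}[\cite{Giv,GKPS}]\label{theorem: GKPS}
There is a quasimorphism $m:\G(L)\to\Z$ that is constant along every path of elements without discriminant points. A positive multiple $\nu$ of its homogenization is monotone, satisfies $\nu(r_t)=t$, and vanishes on isotopies supported in a displaceable set.
\end{thm}

The letter $C$ will denote constants depending only on $p$. Note that, by monotonicity, $\nu$ tends to $0$ at the identity.

\begin{defi}
A covering $X\to M$ of a closed contact $3$-manifold is \emph{admissible} if the following holds for some $p\geq2$ and $a\in(p/2,p)$. The contact manifold $X$ contains a copy of $U_a$, and is the increasing union of relatively compact open sets $X_i\supset U_a$ with contact embeddings $e_i:X_i\to L$ that restrict to the inclusion on $U_a$.
\end{defi}

Fix such a covering and let $Z=U_{a_0}$, where $p/2<a_0<a$. A contact isotopy $\phi=\{\phi_t\}$ of $M$ lifts to an isotopy $\{\widetilde\phi_t\}$ of $X$. An \emph{$i$-extension} of $\phi$ is a contact isotopy $\Phi$ of $L$ such that
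$$\Phi_t=e_i\circ\widetilde\phi_t\quad\text{on }Z,\text{ for all }t.$$
For $i$ large, $X_i$ contains $\bigcup_t\widetilde\phi_t(Z)$, and we obtain an $i$-extension by cutting off the lifted Hamiltonian.

\begin{prop}\label{proposition: transfer}
There is a monotone homogeneous quasimorphism $\mu$ on $\G(M,\xi)$ with the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item For every contact isotopy $\phi$ there are arbitrarily large $i$ such that $|\mu(\phi)-\nu(\Phi)|\leq C$ for all $i$-extensions $\Phi$.
\item If $\phi$ is autonomous, and $\widehat H$ is the Hamiltonian of its lift on $U_a$ with respect to $\alpha_0$, then
$$\min_T\widehat H\leq\mu(\phi)\leq\max_T\widehat H.$$
\end{enumerate}
In particular $\mu$ is positive on positive isotopies.
\end{prop}

\begin{proof}
An isotopy of $L$ that fixes $Z$ pointwise is supported in the displaceable set $\{\rho\geq a_0\}$, so $\nu$ vanishes on it. Hence the values of $\nu$ on two $i$-extensions of the same isotopy differ by at most $C$.

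Next let $\phi^s$, $s\in[0,1]$, be a homotopy with fixed endpoints. For $i$ large, a single cut-off gives a smooth family of $i$-extensions $\Phi^s$. The classes of $\Phi^0$ and $\Phi^1$ differ by that of $s\mapsto(\Phi^0_1)^{-1}\Phi^s_1$, which fixes $Z$ pointwise. So again $|\nu(\Phi^0)-\nu(\Phi^1)|\leq C$. Finally, let $\phi,\psi$ be two isotopies and $i$ large. If $\Psi$ is an $i$-extension of $\psi$, and $\Phi$ is obtained by cutting off $\widetilde\phi$ away from $\bigcup_{s,t}\widetilde\phi_t\widetilde\psi_s(Z)$, then $\{\Phi_t\Psi_t\}$ is an $i$-extension of $\{\phi_t\psi_t\}$.

For each $g\in\G(M,\xi)$ choose a representative, and for large $i$ let $\nu_i(g)$ be the value of $\nu$ on an $i$-extension of it. We have shown that, for any $g$ and $h$,
$$|\nu_i(gh)-\nu_i(g)-\nu_i(h)|\leq C\qquad\text{for all large }i.$$
The sequence $\nu_i(g)$ is bounded. Indeed, $g$ is a finite product of isotopies whose lifts keep $Z$ in the interior of $U_a$, and each of these has one extension that works for all $i$. The limit of $\nu_i$ along a non-principal ultrafilter is therefore a quasimorphism of defect at most $C$. Its homogenization $\mu$ satisfies (i).

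A non-negative isotopy has non-negative extensions, so $\mu\geq-C$ on non-negative isotopies. If $g\leq h$, then $g^{-k}h^k$ is non-negative for all $k\geq1$. Thus $k\mu(h)-k\mu(g)$ is bounded below, and $\mu(g)\leq\mu(h)$.

For (ii), let $K$ be a function on $L$ and $\delta<\min_TK$. Then $K\geq\delta-K_1-K_2$, for some functions $K_1,K_2$ of $\rho$ supported in the two components of $L\setminus T$. The flows of $\delta$, $K_1$ and $K_2$ commute, and $\nu$ vanishes on the last two. So $\nu\geq k\delta$ on the time-$k$ flow of $K$. Now $\phi^k$ has $i$-extensions that are time-$k$ flows of functions $K$ equal to $\widehat H$ on $U_a$. By (i) we get $k\mu(\phi)\geq k\min_T\widehat H-C$ for all $k$. This is the lower bound, and the upper bound follows by inversion. The last assertion holds because a positive isotopy dominates a short Reeb flow.
\end{proof}

\section{Relation with the discriminant metric}\label{section: discriminant}

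To bound $\mu$ on embedded isotopies we have to cut them off without creating discriminant points. We do this by slowing down time very gradually.

We give $X$ the lifts of a contact form and of a Riemannian metric on $M$. Contactomorphisms act on the symplectization $X\times\R$, which we equip with the product metric, and discriminant points correspond to fixed points of this action. The vector field on $X\times\R$ induced by a contact Hamiltonian $H$ is $\R$-invariant and depends linearly on the $1$-jet of $H$. It vanishes exactly where $H=0$ and $dH=0$.

Since $M$ is compact, the distance to a point of $X$ can be smoothed to a proper function with bounded first and second derivatives. So there are compactly supported functions $\chi_j:X\to[0,1]$, equal to $1$ on any given compact set for $j$ large, whose first and second derivatives tend to $0$ uniformly. Given an isotopy $\psi$ of $M$ with Hamiltonian $H_t$, we let $\Psi^j$ be the compactly supported isotopy of $X$ generated by
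$$H^j_t(x)=\chi_j(x)\,H_{\chi_j(x)t}(x).$$
For $j$ large and $X_i\supset\supp\chi_j$ we regard $\Psi^j$, by means of $e_i$, as an $i$-extension of $\psi$.

\begin{lemma}\label{lemma: slow}
As $j\to\infty$, the distance in $X\times\R$ between $\Psi^j_t(x,0)$ and $\widetilde\psi_{\chi_j(x)t}(x,0)$ tends to $0$, uniformly in $x\in X$ and $t\in[0,1]$.
\end{lemma}

\begin{proof}
Put $s=\chi_j(x)$. The isotopy $\{\widetilde\psi_{st}\}$ is generated by $sH_{st}$. Both trajectories stay in a ball around $(x,0)$ of radius independent of $x$ and $j$. On this ball the $1$-jets of $H^j_t$ and $sH_{st}$ differ by $o(1)$, uniformly in $x$. The vector field of $sH_{st}$ is uniformly Lipschitz, so Gronwall's inequality applies.
\end{proof}

\begin{prop}\label{proposition: embedded}
If $\psi_t$ has no discriminant points for $0<t\leq1$, then $|\mu(\psi)|\leq C$. Hence the quasimorphism of an admissible covering is a Maslov quasimorphism.
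\end{prop}

\begin{proof}
We first reduce to the case where $H_t$ is independent of $t$ near $t=0$. For small $t_0$, the graph of $\psi_{t_0}$ in a Weinstein neighborhood of the diagonal of $M\times M\times\R$ is the $1$-jet of a function $f$, and $0$ is a regular value of $f$. Replace the initial piece of $\psi$ by the isotopy whose graphs are the $1$-jets of $sf$, $s\in[0,1]$, and reparametrize to smooth the junction. This preserves the homotopy class and the hypothesis, and now the initial vector field on $M\times\R$ has no zeros. So there is $t_1>0$ such that no time-dependent vector field $C^0$-close to it has a trajectory that closes up in a time $t\in(0,t_1]$. Modify $H_t$ on a very short initial interval so as to make it equal to $H_0$ near $t=0$. This creates no discriminant points for small $t$, by what we just said, nor for larger $t$, by compactness. It changes the class of $\psi$ by an element arbitrarily close to the identity, and hence changes $\mu$ by at most $C$.

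Assume then that $H_t=H_0$ for $t\leq\delta$, where $\delta$ is as small as we like compared with $H_0$. Take $j$ large, and then $i$ as in Proposition \ref{proposition: transfer}(i) such that $X_i$ contains the closed $2$-neighborhood of $\supp\chi_j$. Let $K$ be the function on $L$ that generates, with respect to $\alpha_0$, the contact vector field of $\chi_jH_0$. By Sard's theorem there are arbitrarily small $\epsilon>0$ such that $-\epsilon$ is a regular value of $K$. Let $\Psi$ be the isotopy of $L$ obtained by adding $\epsilon$ times the Reeb field of $\alpha_0$ to the vector field of $\Psi^j$. We claim that, for $\epsilon$ small, no point $x$ is a discriminant point of $\Psi_t$ with $0<t\leq1$.

If $x$ is outside the $1$-neighborhood of $\supp\chi_j$, then $\Psi_t(x)=r_{\epsilon t}(x)\neq x$.

Suppose that $\chi_j(x)t\geq\delta/2$. The maps $\psi_u$ with $u\in[\delta/2,1]$ move all points of $M\times\R$ by at least some positive constant. The claim then follows from Lemma \ref{lemma: slow} for $\epsilon=0$, and for small $\epsilon$ by compactness.

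In the remaining case $\chi_j(x)t<\delta/2$. Up to time $t$ the trajectory has length $O(\delta)+o(1)$, where the implied constant depends only on $H_0$ and the geometry of $M$, and $o(1)$ is small for $j$ large and $\epsilon$ small. So the trajectory lies in the lift of a chart from a fixed finite atlas of $M$. On this chart $\chi_jt\leq\delta$, so up to time $t$ the isotopy is the flow of the autonomous Hamiltonian $K+\epsilon$. Its vector field on the symplectization has there a Lipschitz constant $\ell=O(\chi_j(x))+o(1)$, and thus $t\ell<1$. If the trajectory $c$ is closed, then $\int_0^t\dot c=0$ in coordinates, and
$$\max|\dot c|\leq\int_0^t|\ddot c|\leq t\ell\max|\dot c|.$$
Hence $c$ is constant, contrary to the choice of $\epsilon$. This proves the claim.

By Theorem \ref{theorem: GKPS}, $m(\Psi_t)$ is independent of $t\in(0,1]$. Letting $t\to0$ we get $|\nu(\Psi)|\leq C$. Since $\Psi$ is arbitrarily close to the $i$-extension $\Psi^j$, the result follows.
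\end{proof}

\begin{lemma}\label{lemma: norms}
If $\G(M,\xi)$ has a Maslov quasimorphism $\mu$, then it is not uniformly perfect, and the four norms grow linearly along every Reeb flow. If $\mu$ descends to $\Cont(M,\xi)$, the same holds for this group and the induced norms.
\end{lemma}

\begin{proof}
There is a constant $A$ such that $|\mu|\leq Ak$ on products of $k$ embedded isotopies, and on products of $k$ commutators. So the discriminant and zigzag norms are at least $|\mu|/A$. The fragmentation norm is at least half the zigzag norm \cite[Section 5]{CS}. If $g$ is a product of $k$ positive and any number of negative embedded isotopies, then deleting the negative factors gives an element $\geq g$. Thus $\mu(g)\leq Ak$, which bounds the oscillation norm from below. Along a Reeb flow $\mu$ is linear with positive slope, and the norms grow at most linearly by the triangle inequality. If $\mu$ descends, the lower bounds are the same for all lifts of a contactomorphism.
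\end{proof}

\section{The width of an open solid torus}\label{section: width}

On the boundary of a framed solid torus, with meridional coordinate $\theta$ and longitudinal coordinate $z$, the \emph{slope} of a linear curve is $d\theta/dz$. For $\sigma\in\R$ let $V(\sigma)$ be the standard solid torus
$$\{(\zeta,\theta,z)\ |\ -\infty\leq\zeta\leq\sigma\},\qquad\xi=\ker(d\theta-\zeta\,dz),$$
with the $\theta$-circles collapsed at $\zeta=-\infty$. The substitution $\zeta=-1/\rho$ identifies $V(-1/a)$ with $U_a$. A change of framing identifies $V(\sigma)$ with $V(\sigma+1)$, and the $b$-fold cover of $V(\sigma)$ is $V(b\sigma)$.

Let $X\cong\R^2\times S^1$ be framed and tight. A \emph{core} of $X$ is a compact solid torus $V$ with $X\setminus\Int V\cong T^2\times[0,\infty)$. The \textbf{width} $w(X)\in\R\cup\{+\infty\}$ is the supremum of the slopes of the dividing curves of $\partial V$, over all cores with convex boundary.

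We recall what we need from Honda's classification \cite[Theorems 2.2 and 2.3, Section 4, Proposition 5.1]{Ho}; his slopes are the reciprocals of ours. A \emph{layer} is a minimally twisting tight $T^2\times I$ with convex boundary. Characteristic foliations are adjusted by Giroux flexibility without further mention.
\begin{enumerate}
\renewcommand{\labelenumi}{(H\arabic{enumi})}
\item In a tight solid torus, disjoint convex tori parallel to the boundary cobound a layer. Their slopes are finite and do not decrease as one moves outwards.
\item A layer with distinct boundary slopes is the union of two non-rotative collars and of a layer with two dividing curves on each side. Non-rotative layers are classified by the dividing arcs on a horizontal annulus.
\item A layer with distinct slopes and two dividing curves on each side is determined by its relative Euler class. Exactly two such layers are universally tight. They are convex perturbations of a region $\{\sigma_0\leq\zeta\leq\sigma_1\}$ of the model, with its two coorientations. Their Euler classes are dual to $\pm(v_{\sigma_1}-v_{\sigma_0})$, where $v_\sigma$ is the primitive vector of slope $\sigma$ with positive $z$-component.
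\item Let $k\in\Z$ and $k<\sigma<k+1$, and consider only boundaries with two dividing curves. Gluing in the unique tight solid torus of slope $k$ is a bijection from layers with slopes $k,\sigma$ to tight solid tori of slope $\sigma$. Exactly two of these solid tori are universally tight, and they correspond to the two standard layers.
\end{enumerate}

\begin{lemma}\label{lemma: embedding}
Let $X$ be universally tight, with $w=w(X)$ finite and not an integer. Let $\lfloor w\rfloor<\sigma_0<\sigma<w<\sigma'$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $X$ contains $V(\sigma)$ as a framed core.
\item Given any such core, every compact subset of $X$ lies in a core that embeds in $V(\sigma')$ by a contact embedding restricting to the inclusion on $V(\sigma_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $k=\lfloor w\rfloor$. Take a convex core with slope in $(\sigma,w]$. By (H2), applied to the complement of a thin standard core, we may assume that it has two dividing curves. By (H4) it is standard, after possibly reversing both $\theta$ and $z$. This proves (i).

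For (ii) choose a rational $\sigma_1\in(\sigma_0,\sigma)$. Inside the given $V(\sigma)$, perturb $V(k)$ and $V(\sigma_1)$ to convex cores $N_0\subset N_1$ with two dividing curves. Let $V$ be a convex core containing $V(\sigma)$ and the given compact set in its interior. Its slope $\sigma_2$ lies in $(\sigma_1,w]$. By (H2) we have $V=N_2\cup E$, where $N_2\supset N_1$ has two dividing curves and $E$ is a non-rotative collar.

A horizontal annulus of $E$ has two dividing arcs that cross it, and all the others have both ends on the outer side. If an innermost one joins the consecutive points $x_1,x_2$, attach outside a non-rotative layer in which an arc joins $x_2$ to the next point $x_3$ and all other arcs cross. This lowers the number of endpoints by two and creates no closed curve. Repeating this, we complete $E$ to an invariant layer. So $V$ embeds in the union of $N_2$ with an invariant collar, and it is enough to embed $N_2$ in the interior of $V(\sigma')$.

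By (H4) the layer between $N_0$ and $N_2$ is universally tight, and hence so is the layer between $N_1$ and $N_2$. The layer between $N_0$ and $N_1$ is that of the model. Additivity of the Euler class gives
$$(v_{\sigma_1}-v_k)\pm(v_{\sigma_2}-v_{\sigma_1})=\pm(v_{\sigma_2}-v_k).$$
The three vectors are distinct, so both signs are positive. By (H3) the inclusion of $N_1$ in the model extends to a contactomorphism from $N_2$ to a convex perturbation of $V(\sigma_2)\subset\Int V(\sigma')$.
\end{proof}

\begin{prop}\label{proposition: admissible}
Let $X$ be as in Lemma \ref{lemma: embedding}, and suppose that it covers a closed contact manifold $M$. If $b\geq1$ and $bw\notin\Z$, then the $b$-fold cover $X^b$ of $X$ is an admissible covering of $M$.
\end{prop}

\begin{proof}
Change the framing of $X^b$ so that the slope $bw$ becomes $-1/P$ with $P>1$. Let $p=\lfloor P\rfloor+1$. Then $p/2<P<p$, that is
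$$-2/p<-1/P<-1/p.$$
If $\sigma_0$ and $\sigma'$ are close to $w$, the $b$-fold covers of $V(\sigma_0)$ and $V(\sigma')$ are therefore $U_a$ and $U_{a'}$, with $p/2<a<a'<p$. The embeddings of Lemma \ref{lemma: embedding}(ii) induce isomorphisms on fundamental groups. So they lift to embeddings of arbitrarily large cores of $X^b$ into $U_{a'}\subset L$, equal to the inclusion on $U_a$.
\end{proof}

Theorem \ref{theorem: width} follows from the case $b=1$ and Proposition \ref{proposition: embedded}.

\section{Unboundedness for pseudo-Anosov open books}\label{section: open books}

Let $(M,\xi)$ be hyperbolic and supported by an open book with pseudo-Anosov monodromy and all $k_i\geq2$. Let $\gamma$ be a closed orbit of the associated flow. We choose a framing of $\gamma$, and let $s$ be the slope of the curves in which its local stable leaf meets the boundary of a tubular neighborhood. Thus $\gamma$ is twisted if and only if $s\notin\Z$. If $\gamma=B_i$ we use the page framing, and then $s=1/c_i$ by the definition of the fractional Dehn twist coefficient.

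We will use the following standard properties of pseudo-Anosov flows \cite[Section 4]{FM}. The lifted flow on the universal cover $\widetilde M$ is orbit equivalent to the vertical flow on $\R^2\times\R$. In particular it is a proper action of $\R$. Every stable half-leaf in $\widetilde M$ is properly embedded, and meets each standard flow box in at most one plaque.

It follows that $\gamma$ has infinite order in $\pi_1(M)$. The covering $X=\mathbb{H}^3/\langle\gamma\rangle$ is an open solid torus.

\begin{thm}\label{theorem: computation}
$X$ is universally tight, and $w(X)=s$.
\end{thm}

The plan is to find a contact form on $X$ whose Reeb flow is a smoothing of the pseudo-Anosov flow. We do not need such a form on $M$ itself, where the invariant $2$-form of the flow may fail to be exact. Tightness will come from the following classical observation.

\begin{lemma}\label{lemma: tight}
A simply connected contact $3$-manifold with a complete and proper Reeb flow is tight.
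\end{lemma}

\begin{proof}
The manifold is a principal $\R$-bundle over a simply connected surface $O$. So it is $O\times\R$ with contact form $dt+\lambda$, where $d\lambda$ is an area form. Thus $O$ is a plane, and it has an area-preserving embedding in the standard $\R^2$ \cite{GS}. This lifts to a contact embedding of $O\times\R$ in the standard $\R^3$, which is tight by Bennequin's theorem.
\end{proof}

\subsection{A smooth model of the flow}

View the pseudo-Anosov map on the closed surface obtained by collapsing each boundary component of the page to a marked point. Consider the finite invariant set formed by the marked points, the singularities and the points of $\gamma$. Near one of them, with $n$ prongs, the flat structure gives polar coordinates $u>0$, $\vartheta\in\R/\Z$ in which the invariant area form is $du\wedge d\vartheta$. In these coordinates, and the corresponding ones at the image point, the map is a rotation by a multiple of $1/n$ composed with the time-one map of a constant multiple of the Hamiltonian $u\sin(2\pi n\vartheta)$.

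This Hamiltonian is smooth across $u=0$. We add a collar $-2\leq u\leq0$ and extend the map to it, multiplying the Hamiltonian by a cut-off function of $u$ that vanishes for $u\leq-1$. Except at the marked points, we collapse the circle $u=-2$ to a point. The result is a smooth area-preserving diffeomorphism of the page. In the collars it permutes the rays $\sin(2\pi n\vartheta)=0$, and for $u\leq-1$ it is a rigid rotation.

Let $R$ be its suspension vector field, $\omega$ the closed $2$-form with kernel $R$ induced by the area form, and $t$ the fibration to $\R/\Z$. We extend $R$ and $\omega$ linearly over the solid tori around the binding. Each of the orbits that we modified is now replaced by an invariant solid torus, which we call a \emph{tube}, bounded by the suspension of $\{u=0\}$. It contains a smaller solid torus, near which there are coordinates $(\rho,\theta,z)$ with
$$R=\tau^{-1}(\partial_z+s\,\partial_\theta),\qquad\omega=d\rho\wedge(d\theta-s\,dz).$$
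Here $\rho\geq0$ is an area coordinate, $\tau>0$, and $s$ is the slope of the orbit in question. Around $B_i$ we have $t=\theta$ and $\tau=s=1/c_i$. Around the other orbits $dt=\tau\,dz$. Collapsing the tubes along meridians maps their complement homeomorphically onto the complement of finitely many closed orbits of the pseudo-Anosov flow. It sends orbits to orbits, with a time change bounded above and below.

\begin{lemma}\label{lemma: proper}
The flow of $R$ on $\widetilde M$ is proper.
\end{lemma}

\begin{proof}
Otherwise there are arbitrarily long orbit segments with both ends in a fixed compact set. This is impossible outside the lifted tubes, because the lifted pseudo-Anosov flow is proper. The compact set meets only finitely many lifted tubes. In each of them the longitudinal coordinate grows linearly with time up to a bounded error, because the flow is linear in the inner part and orbits in the collar stay between two consecutive invariant rays.
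\end{proof}

Define a $1$-form $\eta$ on $M$ to be $dt$ outside the solid tori around the binding, and
$$\eta=\tau\,dz+\kappa(\rho)(d\theta-s\,dz)$$
inside, where $\kappa$ is non-decreasing, equal to $\rho$ near the binding and to $1$ near the boundary. Then $\eta(R)=1$ and $d\eta=f\omega$ for a function $f\geq0$.

As in the Thurston--Winkelnkemper construction, there is a $1$-form $\beta$ on $M$ such that $d\beta=\omega$ on each page, and $\beta=\rho(d\theta-s\,dz)+\mathrm{const}\cdot dz$ on the solid tori around the binding. Indeed, once the constants are chosen according to Stokes' theorem, the primitives of $\omega$ on a page with this behavior form a non-empty convex set. We have $\eta\wedge d\beta>0$ everywhere. For $\alpha=\eta+\epsilon\beta$ we compute
\begin{equation}\label{equation: contact}
\alpha\wedge d\alpha=f\,\alpha(R)\,\eta\wedge\omega+\epsilon\,\eta\wedge d\beta+\epsilon^2\beta\wedge d\beta.
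\end{equation}
So for all small $\epsilon>0$ the form $\alpha$ is contact. It is positive on the binding, and $d\alpha$ is positive on the pages. By Giroux's uniqueness theorem \cite{Gi} we may assume that $\xi=\ker\alpha$.

\subsection{A contact form on the covering}

Let $N\subset X$ be the compact lift of the smaller solid torus corresponding to $\gamma$, and $W=X\setminus\Int N$. The complement of a lift of $\gamma$ in $\widetilde M$ is $(\R^2\setminus\{0\})\times\R$, so $\pi_1(\partial N)\to\pi_1(W)$ is an isomorphism. The region between $N$ and the boundary of a large tubular neighborhood of the closed geodesic of $X$ is irreducible and is a deformation retract of $W$. Hence it is a product, and $N$ is a core.

The form $\omega$ has a bounded primitive $\beta'$ on $X$, by an argument of Gromov \cite{Gr}. Apply the homotopy operator of the radial retraction onto the closed geodesic. Moving inwards by a distance $r$ multiplies the lengths of vectors tangent to the equidistant tori by at most $2e^{-r}$, so the integral defining $\beta'$ is uniformly bounded. After subtracting the differential of a compactly supported function, $\beta'=\rho(d\theta-s\,dz)+\mathrm{const}\cdot dz$ near $N$.

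For $\epsilon$ small, the expression \eqref{equation: contact} remains bounded away from zero on $X$ when $\beta$ is replaced by any convex combination of $\beta$ and $\beta'$. The vector field in Gray's theorem is then bounded, hence complete. So there is an isotopy of $X$, moving points by a bounded distance, that takes $\xi$ to the kernel of $\alpha'=\eta+\epsilon\beta'$. We have
$$d\alpha'=(f+\epsilon)\,\omega,\qquad\tfrac12\leq\alpha'(R)\leq2.$$
Thus the Reeb flow of $\alpha'$ is a bounded time change of the flow of $R$. By Lemmas \ref{lemma: tight} and \ref{lemma: proper}, $X$ is universally tight. Near $N$ we have
\begin{equation}\label{equation: tube}
\alpha'=\tau'dz+a\,(d\theta-s\,dz),
\end{equation}
where $\tau'>0$ is a constant, and $a$ is a radial coordinate that increases from $0$ on the axis to some $a_1$ on $\partial N$. The characteristic foliation of the torus with a given value of $a$ has slope $s-\tau'/a$.

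Both bounds on the width come from the fact that orbits cannot cross the stable leaf of $\gamma$. Let $\widehat W$ be the universal cover of $W$, with deck group $\pi_1(\partial N)$.

\begin{lemma}\label{lemma: angle}
There is a flow-invariant function $h:\widehat W\to\R$, whose oscillation on balls of a small fixed radius is uniformly bounded, such that
$$h(\delta x)-h(x)=\int_\delta(d\theta-s\,dz)\qquad\text{for all }\delta\in\pi_1(\partial N).$$
\end{lemma}

\begin{proof}
A stable half-leaf of $\gamma$ contains no other closed orbit, so it avoids the other tubes. Lift it to $X$, and extend it to $\partial N$ by the suspension of an invariant ray. We get a properly embedded invariant annulus $S^1\times[0,\infty)$ in $W$, whose boundary has slope $s$. Let $h(x)$ be the intersection number of its preimage in $\widehat W$ with a path from a base point to $x$, where points of the preimage are counted as lying on its positive side. After multiplication by a non-zero constant, $h$ satisfies the formula.

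A small ball far from $\partial\widehat W$ is mapped, by projection and collapse, into a flow box of $\widetilde M$. Each of the finitely many stable half-leaves of the lift of $\gamma$ meets this box in at most one plaque, and this bounds the oscillation. On a bounded neighborhood of $\partial\widehat W$ the deck group acts cocompactly, and it suffices that $h$ is locally bounded.
\end{proof}

\subsection{Computation of the width}

\begin{proof}[Proof of Theorem \ref{theorem: computation}]
We first show that $w(X)\geq s$. Smooth $h$ with an invariant partition of unity with small supports and bounded derivatives. This gives a function $h_0$ with the same equivariance, such that $dh_0$ and $h_0-h$ are bounded. By a modification over a compact part of $W$ we arrange that $h_0=\theta-sz$ near $\partial\widehat W$. Let $h_\ell$ be the average of $h_0$ along the flow of $R$ for time $\ell$. Then $dh_\ell$ descends to a bounded closed form $\upsilon$ on $W$, equal to $d\theta-s\,dz$ near $\partial W$. Since $h$ is flow-invariant,
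$$|\upsilon(R)|\leq\tfrac2\ell\sup|h_0-h|.$$

Given $A>0$, choose $\ell$ such that $A|\upsilon(R)|\leq\frac14$. Extend $\upsilon$ over $N$ as $\chi(\rho)(d\theta-s\,dz)$, where $\chi$ is non-decreasing, zero near the axis and $1$ near $\partial N$. The forms $\alpha'+c\,\upsilon$, $c\in[0,A]$, are contact on $N$ by \eqref{equation: tube}. On $W$ they have differential $(f+\epsilon)\omega$ and are at least $\frac14$ on $R$. So Gray's theorem applies again. For $c=A$ the core $N$ is a copy of $V\big(s-\tau'/(a_1+A)\big)$. As $A$ is arbitrary, $w(X)\geq s$.

Suppose now that $w(X)>s$. By (H1) there is a convex core $V$ of $(X,\ker\alpha')$, containing $N$ in its interior, with slope $\sigma>s$. Put $a_\sigma=\tau'/(s-\sigma)<0$. Attach to $W$ the manifold $T^2\times[a_\sigma,a_1]$ with the contact form \eqref{equation: tube}. On the torus $a=a_\sigma$ the characteristic foliation consists of circles of slope $\sigma$, and we collapse each of them to a point. With $a-a_\sigma$ as area coordinate this gives a smooth contact form on a Dehn filling $X_\sigma$ of $W$. On the new solid torus the Reeb field is linear, and is transverse to the meridian discs because $s\neq\sigma$.

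Let $\delta$ be a primitive class of slope $\sigma$. The universal cover of $X_\sigma$ is the union of two closed invariant sets, $\widehat W/\langle\delta\rangle$ and $D^2\times\R$. The Reeb flow is complete, and is clearly proper on the second set. To see that it is proper on the first one, suppose that the sequences $x_j$ and $\delta^{n_j}R^{t_j}(x_j)$ converge in $\widehat W$, where $R^t$ denotes the flow. By Lemma \ref{lemma: angle} the numbers $n_j\int_\delta(d\theta-s\,dz)$ are bounded, and hence so are the $n_j$. Then the $t_j$ are bounded by Lemma \ref{lemma: proper}.

By Lemma \ref{lemma: tight}, $X_\sigma$ is tight. But in $X_\sigma$ the convex torus $\partial V$ bounds a solid torus whose meridian is parallel to the dividing curves. A Legendrian realization of this meridian bounds an overtwisted disc, a contradiction.
\end{proof}

If $\gamma$ is twisted, Theorems \ref{theorem: computation} and \ref{theorem: width} give a Maslov quasimorphism on $\G(M,\xi)$.

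\section{Descending to the contactomorphism group}\label{section: descent}

We keep the notation of Section \ref{section: open books}, and assume that $\gamma$ is twisted. For each $b$ with $bs\notin\Z$ let $\mu_b$ be the quasimorphism of the admissible covering $X^b$. We have to show that $\mu_1$ vanishes on every loop $g=\{g_t\}$ of contactomorphisms.

The orbits of $g$ are contractible, because $\pi_1(M)$ has trivial center. A trivialization of $\xi$ over a disc spanning an orbit turns $dg_t|_\xi$ into a loop in $GL^+(2,\R)$. Since $\pi_2(M)=0$, its class $\mas(g)\in\Z$ depends only on $g$. We will see that every $\mu_b(g)$ is a non-zero multiple of $\mas(g)$, and that $\mu_b(g)=0$ for large $b$.

For the first step we recall the definition of $m$ from \cite[Sections 2--4]{GKPS}. A contact isotopy of $L$ lifts to a homogeneous Hamiltonian isotopy $\Phi_t$ of $\C^2\setminus\{0\}$. This has a continuous family of generating functions $F_t$, homogeneous of degree $2$, with $F_0$ quadratic. They are $C^1$ with Lipschitz differential, and smooth near their non-zero fiber critical points. They induce functions $f_t$ on a high-dimensional lens space $\Lambda$, whose fundamental group has prime order $q$ dividing $p$. Critical points of $f_t$ of value $0$ give discriminant points. They are non-degenerate if the discriminant points are, that is if $d\Phi_t$ fixes only the radial direction. Finally
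$$m=\ind\{f_0\leq0\}-\ind\{f_1\leq0\},$$
where $\ind A$ is the integer $d$ such that $H^e(\Lambda;\Z_q)\to H^e(A;\Z_q)$ is non-zero exactly for $0\leq e<d$.

\begin{lemma}\label{lemma: jump}
Suppose that $m$ is not locally constant along a path in $\G(L)$ at an element $\phi$, all of whose discriminant points are non-degenerate. Then, for one of these points $x$, the number $m(\phi)$ differs by at most $C$ from the linear Maslov index of $\{d\Phi_t(x)\}$.
\end{lemma}

\begin{proof}
Let $f$ be the function on $\Lambda$ associated to $\phi$. For small $\epsilon$ its only critical points with value in $[-\epsilon,\epsilon]$ are finitely many non-degenerate ones of value $0$. For nearby elements of the path, the sublevel set at $0$ lies between $A_-=\{f\leq-\epsilon\}$ and $A_+=\{f\leq\epsilon\}$. Hence $\ind A_-<\ind A_+$. By the exact sequence of the pair, $H^e(A_+,A_-;\Z_q)\neq0$ for $\ind A_-\leq e<\ind A_+$. So some critical point of value $0$ has Morse index within $1$ of $\ind\{f\leq0\}$.

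Let $x$ be the corresponding fixed point of $\Phi_1$. The Hessians $Q_t$ of $F_t$, at the fiber critical points corresponding to $(x,\Phi_t(x))$, are generating quadratic forms for $d\Phi_t(x)$. The difference of the Morse indices of $Q_0$ and $Q_1$ is the linear Maslov index of this path, up to a bounded term that depends on conventions (see \cite{Th}). Moreover $Q_0=F_0$ has nullity $4$, so its Morse index is $\ind\{f_0\leq0\}-4$.
\end{proof}

\begin{prop}\label{proposition: loops}
There is a constant $c_b\neq0$ such that $\mu_b(g)=c_b\mas(g)$ for all loops $g$.
\end{prop}

\begin{proof}
Let $\Psi$ be an $i$-extension of $g$, with $i$ so large that $X_i$ contains a disc spanning the orbit of a point of $Z$. Since $\Psi_1$ is the identity on $Z$, the $k$-fold concatenation $\Psi^k$ is an $i$-extension of $g^k$. By Proposition \ref{proposition: transfer}(i) it is enough to show that $m(\Psi^k)=\pm2k\mas(g)+O(1)$ as $k\to\infty$, with a sign that depends only on conventions.

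Let $D=\{\rho\geq a_0\}$, which is invariant by $\Psi_1$. Choose $F\in\G(L)$ mapping $D$ into $\{\rho<p/2\}$. After a generic perturbation, the graph of $F$ is transverse to the union of the graphs of the $r_t$. Then all discriminant points of all the $r_tF$ are non-degenerate.

Consider the path $t\mapsto r_tF\Psi^k$. Since $m$ is a quasimorphism and $\nu(r_t)=t$, the index $m$ is not constant for $t\in[0,C]$. These contactomorphisms have no fixed points in $D$, and agree with $r_tF$ outside $D$. So Lemma \ref{lemma: jump} applies for some $t\in[0,C]$, with $x$ lying over $Z$. The linearized path at $x$ is the $k$-th iterate of a loop in $Sp(4,\R)$, followed by a path in a compact family independent of $k$. The loop preserves the radial vector field, and induces the conformal class of $dg_t|_\xi$ on the symplectic reduction. So its class is $\mas(g)$, and each iterate adds $\pm2\mas(g)$ to the linear Maslov index. The formula follows, because $m(r_tF\Psi^k)-m(\Psi^k)$ is bounded.
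\end{proof}

\begin{prop}\label{proposition: vanishing}
For every loop $g$ we have $\mu_b(g)=0$ for all sufficiently large $b$ with $bs\notin\Z$.
\end{prop}

\begin{proof}
The lift of $g$ to $\widetilde M$ is a loop, so for all $t\in\R$ it moves points by at most some constant $d$. The flow of $R$ on $\widetilde M$ is proper and commutes with a cocompact group of isometries. Hence $\inf_x\mathrm{dist}(x,R^tx)\to\infty$ as $t\to\infty$. Conjugate the Reeb flow of $\alpha'$, at a large time, by the Gray diffeomorphism. We get a contactomorphism $\varphi$ of $(X,\xi)$, contact isotopic to the identity, whose lift to $\widetilde M$ moves every point by a distance between $d+2$ and some constant $d'$. For $b$ large the injectivity radius of $X^b$ exceeds $d'$. Then the lift of $\varphi$ to $X^b$ also moves every point by at least $d+2$.

Fix $k$, and apply Lemma \ref{lemma: slow} to $g^k$ on $X^b$. We obtain an isotopy $\Psi$, supported in a compact set $K$, that moves points by at most $d+1$ and gives an $i$-extension of $g^k$ for all large $i$. No $\varphi\Psi_t$ has a fixed point in $K$. For $i$ large we can cut off the isotopy leading to $\varphi$, and get an element $F\in\G(L)$ that agrees with $\varphi$ on $K$. Two Legendrian $3$-manifolds in a contact $7$-manifold are generically disjoint. So after a small perturbation $F$ has no discriminant points, and the $F\Psi_t$ still have no fixed points in $K$. Outside $K$ they agree with $F$.

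Thus $m(F\Psi)=m(F)$, and $|\nu(\Psi)|\leq C$. By Proposition \ref{proposition: transfer}(i), $\mu_b(g^k)$ is bounded independently of $k$, and so $\mu_b(g)=0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{theorem: twisted} and \ref{theorem: main}]
Since $s\notin\Z$, there are arbitrarily large $b$ with $bs\notin\Z$. Propositions \ref{proposition: loops} and \ref{proposition: vanishing} give $\mas(g)=0$, and then $\mu_1(g)=0$, for every loop $g$. Loops are central in $\G(M,\xi)$, so $\mu_1$ descends to $\Cont(M,\xi)$. Together with Lemma \ref{lemma: norms} this proves Theorem \ref{theorem: twisted}.

If the binding is connected and $c=k/n>1$, then $M$ is hyperbolic by \cite[Theorem 8.3]{IK}. Moreover $k\geq2$, and the binding is twisted because $0<1/c<1$. This proves Theorem \ref{theorem: main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary: random}]
With probability tending to $1$ the monodromy is pseudo-Anosov and $|c|>1$, by results of Maher and Malyutin (see \cite{It}). The walk is symmetric, so the two signs of $c$ are equally likely. The contact structure is overtwisted if $c<-1$ \cite{HKM1}, and tight if $c>1$ \cite{HKM2}.
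\end{proof}

\section{Unit cotangent bundles of surfaces}\label{section: surfaces}

\subsection{Unboundedness for non-orientable surfaces}

We prove Theorem \ref{theorem: surfaces}(i). Choose an embedded M\"obius band in $Q$. The associated covering of $Q$ is $\R^2/(x,y)\sim(x+1,-y)$, with the band lifting to $\{|y|\leq1\}$. So $S^*Q$ is covered by the open solid torus
$$X=\R^3/(x,y,\varphi)\sim(x+1,-y,-\varphi),\qquad\xi=\ker(\cos\varphi\,dx+\sin\varphi\,dy).$$
Its universal cover is the standard $\R^3$. On $\{|\varphi|<\pi/2\}$ put $v=\tan\varphi$ and $z=x+vy/2$. Fix $\kappa>0$, let $\rho=\pi(\kappa^{-2}v^2+\kappa^2y^2)$, and let $\vartheta\in\R/\Z$ be the angle of $(v/\kappa,\kappa y)$. Then $\theta=\vartheta-z/2$ is well defined on the quotient, and
$$\xi=\ker(dz+\rho\,d\vartheta)=\ker\big((1+\rho/2)\,dz+\rho\,d\theta\big).$$
Thus $\{\rho\leq A\}$ is a core $V(-\frac12-\frac1A)$, and $w(X)\geq-\frac12$. For $\kappa$ large it lies in $\{|y|<1\}$, so it embeds in $S^*Q$.

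Suppose that a convex core has slope $\sigma>-\frac12$. Take an even $b$ with $b\sigma\in\Z$. A Legendrian curve parallel to the dividing set of the lifted core is isotopic to the axis of $X^b$. Its twisting with respect to the framing $\partial_y$ of the axis is $b(\sigma+\frac12)>0$. The Legendrian circle $\{y=y_0,\ \varphi=\pi/2\}$ has twisting $0$ with respect to $\partial_y$. For $y_0$ large the two curves cobound an embedded annulus inducing these framings. This contradicts the Thurston--Bennequin inequality \cite{El2} in the tight manifold $X^b$. Hence $w(X)=-\frac12$.

Proposition \ref{proposition: admissible} now applies to every odd $b$, with $P=2$ and $p=3$. The slope of the Clifford torus of $X^b$ is then $bw-\frac16$, so this torus covers $\{\rho=6b\}$. Given a finite set $I$ of odd integers, take $A$ much larger than $6\max I$, and construct all the $\mu_b$, $b\in I$, from the same core $\{\rho\leq A\}$ embedded in $S^*Q$. Let $\phi_b$ be generated by a function on $S^*Q$ that is positive on $\{\rho=6b\}$ and supported near it. By Proposition \ref{proposition: transfer}(ii), $\mu_b(\phi_b)>0$ and $\mu_{b'}(\phi_b)=0$ for $b'\neq b$. So these quasimorphisms are linearly independent. Since $I$ is arbitrary, the result follows.

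\subsection{Boundedness for the torus}

We prove Theorem \ref{theorem: surfaces}(ii). Write $S^*T^2=\R^2/\Z^2\times S^1$, with contact form $\langle u,dq\rangle$ for $u\in S^1\subset\R^2$. Let $E$ be a solid ellipse centered at the origin, and $H_E$ its support function. The flow of $H_E(u)$ is $(q,u)\mapsto(q+t\nabla H_E(u),u)$. It is positive and preserves the contact form. Since $\nabla H_E(u)\in\partial E$, it is embedded for $t\in[0,1]$ as soon as $E\cap\Z^2=\{0\}$.

Let $A\in SL(2,\Z)$ be symmetric with an eigenvalue $\lambda>1$, and let $E_\pm$ be the image under $A^{\pm k}$ of the disc of radius $\frac12$. These ellipses contain no non-zero lattice points, so they define positive embedded isotopies $f_\pm$. Their long axes are orthogonal, so $f_+f_-$ is generated by $H_{E_+}+H_{E_-}\geq\lambda^k/2$.

Given a contact isotopy $\phi$, the isotopy $(f_+f_-)^{-1}\phi$ is therefore negative for $k$ large. A negative isotopy can be subdivided into negative embedded pieces \cite[proof of Lemma 2.1]{CS}. So $\phi$ has a decomposition with only two positive factors. Applying this to $\phi^{-1}$ we get one with only two negative factors, and the oscillation norm of $\phi$ is at most $4$.

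Our methods leave the following cases open.

\begin{q}
Is the discriminant norm bounded for $S^*T^2$? Is the oscillation norm bounded when the flow of Theorem \ref{theorem: twisted} has no twisted orbit, or for the unit cotangent bundle of an orientable surface of higher genus?
\end{q}

\begin{thebibliography}{HKM2}

\bibitem[AA]{AA} S. Allais and P.-A. Arlove, \emph{Spectral selectors and contact orderability}, arXiv:2309.10578.

\bibitem[Ar]{Ar} P.-A. Arlove, \emph{Spectral selectors on strongly orderable contact manifolds and applications}, arXiv:2509.12856.

\bibitem[BZ]{BZ} M. S. Borman and F. Zapolsky, \emph{Quasimorphisms on contactomorphism groups and contact rigidity}, Geom. Topol. \textbf{19} (2015).

\bibitem[BC]{BC} J. Bowden and V. Colin, \emph{On the finiteness of Anosov flows on $3$-manifolds via contact geometry}, arXiv:2609.03700.

\bibitem[BIP]{BIP} D. Burago, S. Ivanov and L. Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. \textbf{52} (2008).

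\bibitem[CH]{CH} V. Colin and K. Honda, \emph{Reeb vector fields and open book decompositions}, J. Eur. Math. Soc. \textbf{15} (2013).

\bibitem[CS]{CS} V. Colin and S. Sandon, \emph{The discriminant and oscillation lengths for contact and Legendrian isotopies}, J. Eur. Math. Soc. \textbf{17} (2015), arXiv:1205.2102.

\bibitem[CM]{CM} S. Courte and P. Massot, \emph{Contactomorphism groups and Legendrian flexibility}, arXiv:1803.07997.

\bibitem[El1]{El1} Y. Eliashberg, \emph{New invariants of open symplectic and contact manifolds}, J. Amer. Math. Soc. \textbf{4} (1991).

\bibitem[El2]{El2} Y. Eliashberg, \emph{Contact $3$-manifolds twenty years since J. Martinet's work}, Ann. Inst. Fourier \textbf{42} (1992).

\bibitem[EP]{EP} Y. Eliashberg and L. Polterovich, \emph{Partially ordered groups and geometry of contact transformations}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem[EnP]{EnP} M. Entov and L. Polterovich, \emph{Calabi quasimorphism and quantum homology}, Int. Math. Res. Not. (2003).

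\bibitem[EH]{EH} J. Etnyre and K. Honda, \emph{Cabling and transverse simplicity}, Ann. of Math. \textbf{162} (2005).

\bibitem[FM]{FM} S. Fenley and L. Mosher, \emph{Quasigeodesic flows in hyperbolic $3$-manifolds}, Topology \textbf{40} (2001).

\bibitem[FPR]{FPR} M. Fraser, L. Polterovich and D. Rosen, \emph{On Sandon-type metrics for contactomorphism groups}, arXiv:1207.3151.

\bibitem[Fr]{Fr} D. Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology \textbf{22} (1983).

\bibitem[Gi]{Gi} E. Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proceedings of the ICM, Beijing, 2002, Vol. II.

\bibitem[Giv]{Giv} A. Givental, \emph{Nonlinear generalization of the Maslov index}, Adv. Soviet Math. \textbf{1} (1990).

\bibitem[GKPS]{GKPS} G. Granja, Y. Karshon, M. Pabiniak and S. Sandon, \emph{Givental's non-linear Maslov index on lens spaces}, Int. Math. Res. Not. (2021), arXiv:1704.05827.

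\bibitem[GS]{GS} R. Greene and K. Shiohama, \emph{Diffeomorphisms and volume-preserving embeddings of noncompact manifolds}, Trans. Amer. Math. Soc. \textbf{255} (1979).

\bibitem[Gr]{Gr} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. \textbf{33} (1991).

\bibitem[Ho]{Ho} K. Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. \textbf{4} (2000).

\bibitem[HKM1]{HKM1} K. Honda, W. Kazez and G. Mati\'c, \emph{Right-veering diffeomorphisms of compact surfaces with boundary}, Invent. Math. \textbf{169} (2007).

\bibitem[HKM2]{HKM2} K. Honda, W. Kazez and G. Mati\'c, \emph{Right-veering diffeomorphisms of compact surfaces with boundary II}, Geom. Topol. \textbf{12} (2008).

\bibitem[It]{It} T. Ito, \emph{On a structure of random open books and closed braids}, arXiv:1504.04446.

\bibitem[IK]{IK} T. Ito and K. Kawamuro, \emph{Essential open book foliations and fractional Dehn twist coefficient}, Geom. Dedicata \textbf{187} (2017), arXiv:1208.1559.

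\bibitem[Th]{Th} D. Th\'eret, \emph{A Lagrangian camel}, Comment. Math. Helv. \textbf{74} (1999).

\bibitem[Tr]{Tr} J. Tripp, \emph{Contact structures on open $3$-manifolds}, J. Symplectic Geom. \textbf{4} (2006).

\bibitem[Za]{Za} F. Zapolsky, \emph{Quasi-morphisms on contactomorphism groups and Grassmannians of $2$-planes}, arXiv:1902.02403.

\bibitem[Zu]{Zu} J. Zung, \emph{Pseudo-Anosov representatives of stable Hamiltonian structures}, preprint, 2024.

\end{thebibliography}

\end{document}
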